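\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Consequences of Christol's conjecture via motives of rational diagonals}
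\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Christol's conjecture predicts that every D-finite counting series of at most exponential growth is the diagonal of a rational function, and so lies within reach of analytic combinatorics in several variables. We prove that this conjecture implies three long-standing conjectures on smooth projective varieties over number fields: the existence of infinitely many primes of ordinary reduction, Ogus's conjecture on Frobenius-invariant de Rham classes, and the effectivity form of Grothendieck's generalized Hodge conjecture. Only one special case is used, namely that dividing the $m$th coefficient of a diagonal by $m$ gives a diagonal whenever it introduces only finitely many primes into the denominators. The proof rests on an unconditional obstruction to being a diagonal, which applies to any number of variables and makes no reference to denominators. We attach a D-finite series to each middle-dimensional de Rham class, and show that if this series is a diagonal then the class has motivic coniveau at least one. On a surface, the series is a diagonal exactly when the class is a combination of divisor classes.

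\medskip
\noindent\textbf{R\'esum\'e.}
Nous montrons que la conjecture de Christol sur les diagonales de fractions rationnelles entra\^ine, pour les vari\'et\'es projectives lisses sur un corps de nombres, l'existence d'une infinit\'e de places ordinaires, la conjecture d'Ogus et la conjecture d'effectivit\'e de Grothendieck. La preuve repose sur une obstruction motivique inconditionnelle.
\end{abstract}

\maketitle

%-------------------------------------------------
\section{Introduction}
%-------------------------------------------------

Diagonals of rational functions have become a standard tool in the enumeration of lattice walks. Starting from the orbit sums of Bousquet-M\'elou and Mishna~\cite{BoMi10}, Melczer and Wilson~\cite{MeWi} wrote the generating functions of 19 quadrant models as diagonals. This let them prove asymptotic formulas which had resisted an approach through differential equations. The other four D-finite models are algebraic, and hence are diagonals too. One would like to know whether every D-finite counting problem admits such a representation.

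Call $f\in\Q[[t]]$ \emph{globally bounded} if it has positive radius of convergence and $bf(ct)\in\Z[[t]]$ for some positive integers $b,c$. Diagonals over $\Q$ are globally bounded and D-finite~\cite{Lip88}, and \emph{Christol's conjecture}~\cite{Chr90} asserts the converse; see~\cite{Litt} for a recent discussion. It has been verified for families of hypergeometric series by Christol, by Abdelaziz, Koutschan and Maillard~\cite{AKM}, and by Bostan and Yurkevich~\cite{BoYu}. For series already known to be diagonals, Hassani, Maillard and Zenine~\cite{HMZ} and Harder and Kramer-Miller~\cite{HaKM} have studied how many variables are needed.

A basic difficulty is that, to our knowledge, the only way of showing that a convergent D-finite series is \emph{not} a diagonal has been to show that it is not globally bounded. Such a test cannot reveal what the conjecture claims. This is so even for the following special case, in which ``almost all'' means all but finitely many.

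\begin{quote}
\textbf{(I)} Let $\sum_{m\geq1}a_mt^m\in\Q[[t]]$ be a diagonal. If $\sum_{m\geq1}a_mt^m/m$ has $p$-integral coefficients for almost all primes $p$, then it is a diagonal.
\end{quote}

Division by $m$ is familiar in lattice path enumeration. It occurs in the cycle lemma, and in the expressions of Bostan et al.~\cite{BCHKP} for quadrant walks as integrals of hypergeometric functions. When $\sum a_mt^m$ is algebraic, (I) holds by work of the Chudnovskys and Andr\'e~\cite{And89}.

\begin{table}[ht]
\centering
{\small
\begin{tabular}{|c|p{2.4cm}|p{7.8cm}|p{3.6cm}|}
\hline
\# & Conjecture & Statement & Some known cases \\ \hline
1 & Effectivity \cite{Gro69} & If $h^{i,k-i}(X)=0$ for all $i<c$, then the Hodge structure $H^k(X)(c)$ is a direct summand of $H^{k-2c}(Y)$ for some smooth projective $Y$. & $k-2c\leq1$ \\ \hline
2 & Ogus \cite{Ogus} & A class $v\in H^{2c}_{\dR}(X/K)$ with $\phi_\fp v=p^cv$ for almost all primes $\fp$ is an absolute Hodge class. & CM and some other abelian varieties \cite{Ogus,Tang} \\ \hline
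3 & Ordinarity (see \cite{JoRa}) & For infinitely many primes $\fp$, the Newton and Hodge polygons of $X$ agree in every degree. & Abelian surfaces \cite{Ogus}, K3 surfaces \cite{BoZa} \\ \hline
\end{tabular}}
\vspace{0.05in}
\caption{Three consequences of Christol's conjecture. Here $X$ is any smooth projective variety over a number field $K$, and $\phi_\fp$ is the crystalline Frobenius at a prime $\fp$ above $p$.}
\label{tab:main}
\end{table}

\subsection{Our Contribution}
We prove that \emph{statement} (I), \emph{and hence Christol's conjecture, implies all three conjectures in Table~\ref{tab:main}}. To our knowledge each of them is open. The third contains Serre's conjecture that an abelian variety over a number field has infinitely many ordinary primes. It also contains the weak ordinarity conjecture of Musta\c{t}\u{a} and Srinivas~\cite{MuSr} over number fields, and the assertion that $p\nmid\tau(p)$ infinitely often for Ramanujan's function $\tau$. We neither prove nor disprove Christol's conjecture. What we show is that any proof of it must settle these problems, and that a counterexample to any one of them refutes it.

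The main step, Theorem~\ref{thm:main}, is unconditional. To a class $v\in H^n_{\dR}(X)$, with $n=\dim X$, we attach a series $f_v=\sum a_mt^m/m$ of the kind appearing in (I). We show that if $f_v$ is a diagonal, in any number of variables, then $v$ lies in a part of $H^n(X)$ that is a Tate twist of cohomology of degree $n-2$. On the other hand, the denominators of $f_v$ are controlled by Frobenius. Statement (I) connects these two properties, and the three rows of Table~\ref{tab:main} come from three choices of $v$.

Several of our tools are due to others. Deligne~\cite{Del84} and Christol~\cite{Chr85} interpreted diagonals as integrals over vanishing cycles. The control of expansion coefficients by Frobenius goes back to Katz~\cite{Katz}; see also Beukers and Vlasenko~\cite{BeVl}, and Pa\c{s}ol and Zudilin~\cite{PaZu} for antiderivatives of modular forms. The principle that an identity between period functions has a motivic explanation is that of Ayoub~\cite{Ayoub}, although we prove the form we need directly.

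Section~\ref{sec:forms} defines the series $f_v$ and expresses diagonals as integrals. Section~\ref{sec:motives} states the results on motives and Frobenius that we use. The obstruction is proved in Section~\ref{sec:obstruction}, and Table~\ref{tab:main} is deduced from it in Section~\ref{sec:consequences}. Some questions are left for Section~\ref{sec:conclusion}.

%-------------------------------------------------
\section{Diagonals of Differential Forms}
\label{sec:forms}
%-------------------------------------------------

Varieties are defined over $\Qb\subset\C$, and singular (co)homology has rational coefficients. For a power series $h$ in $z_1,\dots,z_n$ we write
\[ \Delta h=\sum_{m\geq0}\big([z_1^m\cdots z_n^m]h\big)\,t^m. \]
A \emph{diagonal} is a series $\Delta R$ with $R$ a rational function over $\Qb$ that is regular at the origin. Diagonals form a $\Qb$-vector space stable under Galois conjugation. By Denef and Lipshitz~\cite{DeLi}, this space contains $\Delta h$ for every algebraic power series $h$ over $\Qb$. Averaging over conjugates shows that a diagonal in $\Q[[t]]$ comes from a rational function over $\Q$.

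Christol's conjecture implies (I). Indeed, $\sum a_mt^m/m$ is D-finite, and it is globally bounded because at each exceptional prime $p$ division by $m$ costs at most a factor $p^m$. Moreover, (I) implies the same statement over any number field $K$, since the coordinates of a series in a $\Q$-basis of $K$ are linear combinations of its conjugates.

Let $X$ be a smooth connected variety of dimension $n$. A \emph{chart} consists of an affine open set $U\subset X$, a point $P\in U$, and an \'etale map $z=(z_1,\dots,z_n):U\to\mathbb{A}^n$ with $z(P)=0$. A regular $n$-form on $U$ can be written
\[ \Omega=h\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_n}{z_n}, \]
where $h$ is regular on $U$ and divisible by $z_1\cdots z_n$. The expansion of $h$ at $P$ is an algebraic power series, and we set $a_m(\Omega)=[z_1^m\cdots z_n^m]h$. If $\Omega=d\eta$ with $\eta$ regular near $P$, then $h=\sum_iz_i\,\partial h_i/\partial z_i$ for functions $h_i$ regular near $P$. Therefore
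\begin{equation}\label{eq:exact}
a_m(d\eta)=m\,[z_1^m\cdots z_n^m](h_1+\cdots+h_n).
\end{equation}

Given $v\in H^n_{\dR}(X)$, choose a form $\Omega$ representing its restriction to $U$ and define
\[ f_v(t)=\sum_{m\geq1}\frac{a_m(\Omega)}{m}\,t^m, \qquad\text{so that}\qquad tf_v'(t)=\Delta h \]
is a diagonal. By Equation~\eqref{eq:exact}, another choice of $\Omega$ changes $f_v$ by a diagonal.

\begin{lemma}\label{lem:divisor}
If $v$ vanishes on a non-empty Zariski open subset of $X$, then $f_v$ is a diagonal.
\end{lemma}

\begin{proof}
By the theorem of Bloch and Ogus~\cite{BlOg}, such a class vanishes on a Zariski neighbourhood of any given point. Thus $\Omega$ is exact near $P$, and Equation~\eqref{eq:exact} applies.
\end{proof}

\subsection{Integral expressions}\label{sec:integrals}
Fix a chart and let $\pi=z_1\cdots z_n$. If $B\subset\mathbb{G}_m$ is a small enough dense open set, then $U_B=\pi^{-1}(B)\to B$ is a locally trivial fibration whose fibres $U_t$ are smooth and affine of dimension $n-1$. On a smooth variety we identify homology with compactly supported cohomology by Poincar\'e duality, and always use the weights of the latter. The local system $\bV=R^{n-1}\pi_!\Q$ then has fibres $H_{n-1}(U_t)$. We have $H^i_c(U_t)=0$ for $i<n-1$, and $H^0_c(B,\cdot)$ vanishes on local systems. The Leray spectral sequence therefore gives
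\begin{equation}\label{eq:leray}
H^1_c(B,\bV)=H^n_c(U_B),\qquad\text{that is,}\qquad H_1(B,\bV)=H_n(U_B).
\end{equation}
Here a path in $B$ carrying a cycle of the fibre corresponds to the chain which the cycle sweeps out.

Let $T$ be the torus $|z_1|=\cdots=|z_n|=\epsilon$ near $P$. Its slices $\gamma_t=T\cap U_t$ define a section $\gamma$ of $\bV$ over a punctured disc around $t=0$. For any regular function $h$ on $U$, termwise integration gives
\begin{equation}\label{eq:period}
(\Delta h)(t)=\int_{\gamma_t}\omega_h,\qquad
\omega_h=\frac{h}{(2\pi i)^{n-1}}\,\frac{dz_2}{z_2}\wedge\cdots\wedge\frac{dz_n}{z_n}.
\end{equation}
We need a chart in which $\gamma$ sees enough of the topology of $X$.

\begin{lemma}\label{lem:pencil}
Let $X$ be smooth, connected and projective of dimension $n\geq2$. There are sections $s_0,s$ of a very ample line bundle, and a chart on which $s\neq0$ and $\pi=s_0/s$, with the following property. The general divisor $D_t=\{s_0=ts\}$ is smooth, and the images of $\gamma_t$ under monodromy in $t$ span
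\[ H_{\van}=\ker\big(H_{n-1}(D_t)\to H_{n-1}(X)\big). \]
\end{lemma}

\begin{proof}
Embed $X$ in projective space and pick $P\in X$. Choose linear forms $\ell_0,\dots,\ell_n$ such that $\ell_0(P)\neq0$ and the $\ell_i/\ell_0$, $i\geq1$, are coordinates centred at $P$. Take $L=\mO(e)$, with $e>n$ so large that $K_X\otimes L$ has a section $\kappa$ with $\kappa(P)\neq0$. Put $s_0=\ell_0^{e-n}\ell_1\cdots\ell_n$. Every section $s$ of $L$ with $s(P)\neq0$ gives a chart with $\pi=s_0/s$, namely $z_1=\ell_1\ell_0^{e-1}/s$ and $z_i=\ell_i/\ell_0$ for $i\geq2$.

Suppose that $D_t$ is smooth for small $t\neq0$. The cycle $\gamma_t$ lies in a ball around $P$, so its class lies in $H_{\van}$. The residue of $\kappa/(s_0-ts)$ is a holomorphic $(n-1)$-form on $D_t$. If $\kappa/s=u\,dz_1\wedge\cdots\wedge dz_n$, then the integral of this form over $\gamma_t$ is $\pm(2\pi i)^{n-1}(\Delta u)(t)$. As $u(P)\neq0$, the class of $\gamma_t$ is non-zero.

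Let $\mathcal{U}\subset|L|$ be the set of smooth divisors. By Picard--Lefschetz theory, $\pi_1(\mathcal{U})$ acts irreducibly on $H_{\van}$~\cite[Thm 3.27]{Voisin}. Choose a dense open set $\Lambda$ of lines through $[s_0]$ over which $s(P)\neq0$ and the singular members form a finite \'etale cover. The corresponding open set $\mathcal{U}_\Lambda\subset\mathcal{U}$ is a fibre bundle over $\Lambda$ whose fibres are punctured lines, and $\pi_1(\mathcal{U}_\Lambda)$ maps onto $\pi_1(\mathcal{U})$.

Let $\mathcal{T}\subset\mathcal{U}_\Lambda$ be a thin bundle of punctured discs around $[s_0]$, one in each line. The cycles $\gamma_t$ vary continuously with $s$, so they span a local system of rank one on $\mathcal{T}$. Let $B_0$ be the fibre over a $\Qb$-point of $\Lambda$. Since $\pi_1(\mathcal{T})$ maps onto $\pi_1(\Lambda)$, we have $\pi_1(\mathcal{U}_\Lambda)=\pi_1(B_0)\cdot\pi_1(\mathcal{T})$. The orbits of $\gamma_t$ under $\pi_1(B_0)$ and under $\pi_1(\mathcal{U})$ thus have the same span, which is $H_{\van}$ by irreducibility.
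\end{proof}

From now on, $f_v$ is always formed in a chart given by Lemma~\ref{lem:pencil}.

%-------------------------------------------------
\section{Motives and Frobenius}
\label{sec:motives}
%-------------------------------------------------

Our arguments pass from one variety to another, and must preserve both Hodge structures and Frobenius. The motives of Nori and Andr\'e provide this without appeal to any conjecture. The book of Huber and M\"uller-Stach~\cite{HuMS} is a general reference. In the next statement, part (2) is due to Andr\'e~\cite{And96} and Arapura~\cite{Ara}. Part (3) is due to Ivorra and Morel~\cite{IvMo} and Terenzi~\cite{Ter}, together with Deligne's semisimplicity theorem~\cite{DelH}.

\begin{theorem}[\cite{And96,Ara,HuMS,IvMo,Ter}]\label{thm:motives}
\leavevmode
\begin{enumerate}
\item Nori's motives over $\Qb$ form a Tannakian category $\mM$ with an exact faithful tensor functor to mixed Hodge structures. The groups $H^i(Z)$ and $H^i_c(Z)$ of any variety $Z$, the usual maps between them, and the weight filtration $W$ lift to $\mM$.
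\item The pure objects of $\mM$ are Andr\'e's motives, and are semisimple. A pure motive $M$ of weight $w$ satisfies $M^\vee\cong M(w)$, and is a summand of $H^{w+2c}(Y)(c)$ for some smooth projective $Y$ and some $c\geq0$. Morphisms of pure motives are \emph{motivated}: they are built from algebraic cycles and the inverses of hard Lefschetz isomorphisms. Motivated classes are absolute Hodge classes.
\item On a smooth connected curve $B$ there is a Tannakian category of \emph{motivic local systems}, with an exact faithful tensor functor to local systems. It is part of a six-functor formalism compatible with the topological one, and equal to $\mM$ over a point. In particular it contains constant objects and the local systems $R^i\pi_!\Q$ of locally trivial families. Fibres at $\Qb$-points and the groups $H^i(B,\cdot)$ and $H^i_c(B,\cdot)$ are motives. Adjunction, Gysin and K\"unneth maps, long exact sequences and Leray spectral sequences are motivic. Every object has a finite weight filtration whose graded pieces have semisimple monodromy.
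\end{enumerate}
\end{theorem}

We call a pure motive of weight $w$ \emph{effective} if it is a summand of $H^w(Y)$ for some smooth projective $Y$, not necessarily connected. By taking linear sections or products with projective spaces, we may then assume that $Y$ has pure dimension $w$. A mixed motive is effective if its weight-graded pieces are. A motive $M$ is \emph{negligible} if $M(1)$ is effective. Both properties pass to subquotients and extensions. We use two standard facts.
\begin{itemize}
\item[(E1)] Every $H^i_c(Z)$ is effective. This follows by induction on $\dim Z$, comparing a dense smooth open subset with $Z$ and with a smooth projective compactification.
\item[(E2)] If $Z$ is projective and $\dim Z<n$, then $\Gr^W_nH^n(Z)$ is negligible. Indeed, it embeds in $H^n$ of a resolution~\cite{DelH}, and on a component of dimension $e<n$ hard Lefschetz gives $H^n\cong H^{2e-n}(e-n)$.
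\end{itemize}
For $X$ smooth and projective of pure dimension $n$, let
\[ N(X)\subset H^n(X) \]
be the largest negligible submotive. Writing $\Fil$ for the Hodge filtration, we have $\Fil^nN(X)_{\dR}=0$.

Now let $X$ be defined over a number field $K$. For almost all primes $\fp$, the completed local ring $\mO_\fp$ is unramified over $\Z_p$ and $X$ has a smooth projective model over it with torsion-free Hodge cohomology. We only consider such primes. The de Rham cohomology of the model carries the crystalline Frobenius $\phi=\phi_\fp$, which is semilinear for the Frobenius $\sigma$ of $\mO_\fp$. We write $H_\fp$ for this cohomology in degree $n$, and put
\[ \psi=p^n\phi^{-1}. \]

\begin{prop}[Mazur~\cite{Mazur}, Berthelot and Ogus~{\cite[\S8]{BeOg}}; see also~{\cite[\S8.1]{BMS}}]\label{prop:mazur}
\leavevmode
\begin{enumerate}
\item In each degree the Newton polygon of $\phi$ lies on or above the Hodge polygon, with the same endpoints.
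\item $\psi H_\fp\subset\Fil^nH_\fp+pH_\fp$.
\item Step $n-1$ of the Nygaard filtration is a complex of sheaves $\mN$ on the special fibre, with maps $\iota,\phi'$ to the crystalline complex satisfying $p^{n-1}\phi'=\phi\iota$. One has\footnote{If $y$ comes from step $i$ and its divided Frobenius vanishes modulo $p$, then $y$ lifts to step $i+1$, because the conjugate spectral sequence degenerates. Induction on $i$ gives the displayed equality.}
\[ \iota H^n(\mN)=\{x\in H_\fp:\phi x\in p^{n-1}H_\fp\}. \]
On the $p$-adic completion of an affine open set with a Frobenius lift $\Phi$, the complex $\mN$ is represented by $p^{n-1}\mO\to\cdots\to p\,\Omega^{n-2}\to\Omega^{n-1}\to\Omega^n$, with $\iota$ the inclusion and $\phi'=p^{1-n}\Phi^*$.
\end{enumerate}
\end{prop}

By Theorem~\ref{thm:motives}(2), the de Rham realization of a morphism of pure motives is defined over a number field and respects $\Fil$. For almost all $\fp$ it also preserves the integral lattices and commutes with $\phi$, where the twist $M\mapsto M(1)$ divides $\phi$ by $p$. We enlarge $K$ and discard finitely many primes whenever this is needed.

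%-------------------------------------------------
\section{The Obstruction}
\label{sec:obstruction}
%-------------------------------------------------

We can now state our main result, which assumes no conjecture.

\begin{theorem}\label{thm:main}
Let $X$ be smooth, connected and projective of dimension $n\geq2$, and let $v\in H^n_{\dR}(X)$.
\begin{itemize}
\item[(a)] If $f_v$ is a diagonal, then $v\in N(X)_{\dR}$.
\item[(b)] For almost all $\fp$ the following holds. If $\psi^jv\in p^jH_\fp$ for all $j\geq0$, then $f_v$ has $\fp$-integral coefficients.
\end{itemize}
\end{theorem}

\subsection{The Local System Generated by a Cycle}
A local subsystem of a motivic local system need not be motivic. We first give a condition under which it is. Let $B\subset\mathbb{G}_m$ be a dense open set, and let $\gamma$ be a section of a local system $\bV$ on $B$ over a punctured disc around $0$. Write $\partial\gamma\in H_1(B,\bV)=H^1_c(B,\bV)$ for the class of a small circle with coefficient $\gamma$. There is an exact sequence
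\[ H^0(B,\bV)\longrightarrow\bigoplus_{x\in\mathbb{P}^1\setminus B}H^0(\text{punctured disc at }x,\bV)\longrightarrow H^1_c(B,\bV). \]
A global section which vanishes near $\infty$ is zero, so $\partial$ is injective.

\begin{lemma}\label{lem:generated}
Suppose that $\bV$ is motivic and that $\partial\gamma$ is the image of $1$ under a morphism of motives $\Q\to H^1_c(B,\bV)$. Then the local subsystem generated by $\gamma$ is a motivic subobject of $\bV$.
\end{lemma}

\begin{proof}
The hypothesis passes to motivic quotients of $\bV$. It also passes to motivic subobjects $\bV_1$ containing $\gamma$, because the vanishing of $H^0_c$ makes $H^1_c(B,\bV_1)\to H^1_c(B,\bV)$ injective. We may therefore assume that no proper motivic subobject contains $\gamma$, and must show that $\gamma$ generates $\bV$.

The space $M=H^0(B,\bV^\vee\otimes\Gr^W\bV)$ of all maps of local systems $\bV\to\Gr^W\bV$ is a motive. Let $\bS$ be the image of the motivic evaluation map $\bV\to M^\vee\otimes\Gr^W\bV$. The local system $\Gr^W\bV$ is semisimple and contains every simple constituent of $\bV$. Hence $\bS$ is semisimple, and every simple quotient local system of $\bV$ factors through $\bS$. It suffices to prove that the image $\bar\gamma$ of $\gamma$ generates $\bS$.

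The algebra $A=H^0(B,\bS^\vee\otimes\bS)$ of endomorphisms of the local system $\bS$ is a motive, and its action on $H^1_c(B,\bS)$ is motivic. By hypothesis the map
\[ A\longrightarrow H^1_c(B,\bS),\qquad a\longmapsto a\,\partial\bar\gamma=\partial(a\bar\gamma) \]
is then a morphism of motives. Since $\partial$ is injective, its kernel is $J=\{a\in A:a\bar\gamma=0\}$, so $J$ is a motive. The kernel of $\bS\to J^\vee\otimes\bS$ is a motivic subobject containing $\bar\gamma$. By our assumption it is all of $\bS$, and thus $J=0$. If $\bar\gamma$ generated a proper local subsystem, projection onto a complement would be a non-zero element of $J$.
\end{proof}

\subsection{Classes Whose Series Is a Diagonal}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Suppose that $f_v=\Delta R$, with $R$ rational in $d$ variables. Replacing one variable by a product of two, we may assume $d\geq2$. The set $U'\subset\mathbb{A}^d$ where the denominator of $R$ does not vanish is a chart at the origin. Apply Section~\ref{sec:integrals} to $U$ and to $U'$, over a common base $B$ on which the divisors $D_t$ are smooth. We obtain motivic local systems $\bV,\bV'$ with sections $\gamma,\gamma'$ near $0$. Let
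\[ \bE\subset\bV\oplus\bV' \]
be the local subsystem generated by $(\gamma,\gamma')$.

\smallskip
\emph{Step 1: $\bE$ is motivic.} Under Equation~\eqref{eq:leray}, $\partial\gamma$ is the class of the torus $T$. Choose a normal crossing compactification of $U_B$ which agrees with $U$ near $P$. Integration over $T$ is, up to a constant, the $n$-fold residue at $P$, so it vanishes on $W_{2n-1}H^n(U_B)$~\cite{DelH}. By duality, $\partial\gamma\in W_0H^n_c(U_B)$. By (E1) this motive is a summand of some $H^0(Y)$, and so is a sum of copies of $\Q$. The same holds for $\gamma'$. Hence Lemma~\ref{lem:generated} applies to $(\gamma,\gamma')$.

It follows that the image $M$ of the composite
\[ H^1_c(B,\bE)\longrightarrow H^1_c(B,\bV)=H^n_c(U_B)\longrightarrow H^n(X) \]
is a submotive of $H^n(X)$. Note also that the fibres of $\bE$ are effective, by (E1).

\smallskip
\emph{Step 2: $v$ is orthogonal to $M$.} By Equation~\eqref{eq:period}, the identity $tf_v'=\Delta h$ says that
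\begin{equation}\label{eq:relation}
d\left(\int_{\delta'_t}\omega_R\right)=\left(\int_{\delta_t}\omega_h\right)\frac{dt}{t}
\end{equation}
for $(\delta,\delta')=(\gamma,\gamma')$. By analytic continuation and linearity, Equation~\eqref{eq:relation} holds for every local section $(\delta,\delta')$ of $\bE$. An element of $H_1(B,\bE)$ is represented by a sum $\sum_kc_k\otimes(\delta_k,\delta_k')$ with zero boundary, where the $c_k$ are paths. Its image in $H_n(X)$ is the cycle $\Gamma$ swept out by the $\delta_k$. By Fubini's theorem,
\[ \frac{1}{(2\pi i)^{n-1}}\int_\Gamma\Omega
=\sum_k\int_{c_k}\left(\int_{\delta_k}\omega_h\right)\frac{dt}{t}
=\sum_k\left[\int_{\delta_k'}\omega_R\right]_{c_k(0)}^{c_k(1)}=0. \]
Thus $v\in M^\perp\otimes\C$ for the Poincar\'e pairing on $H^n(X)$.

\smallskip
\emph{Step 3: $H^n(X)/M$ is negligible.} Call a motive \emph{small} if its graded piece of weight $n$ is negligible. Small motives are closed under subquotients and extensions. If $\bK$ is a motivic local system on $B$ with effective fibres, then
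\begin{equation}\label{eq:small}
H^2_c(B,\bK)\ \text{is small},
\end{equation}
because the Gysin map at a point $b\in B$ presents it as a quotient of $\bK_b(-1)$.

Let $\mX=\{(x,t)\in X\times B:x\in D_t\}$, and let $\bH^i$ be the motivic local system with fibres $H^i(D_t)$. The inclusion $U_B\subset X$ factors through the smooth $n$-fold $\mX$, so $H^n_c(U_B)\to H^n(X)$ factors through $H^n_c(\mX)$. Its cokernel is pure of weight $n$ and embeds in $H^n(X\setminus U_B)$, and is therefore small by (E2). Hence $H^n_c(\mX)\to H^n(X)$ has small cokernel too. The Leray spectral sequence gives an exact sequence
\[ H^2_c(B,\bH^{n-2})\longrightarrow H^n_c(\mX)\longrightarrow H^1_c(B,\bH^{n-1})\longrightarrow0, \]
whose first term is small by~\eqref{eq:small}. So it is enough to show that
\begin{equation}\label{eq:goal}
H^1_c(B,\bE)\longrightarrow H^1_c(B,\bH^{n-1})
\end{equation}
has small cokernel.

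This map is induced by $\bE\to\bV\to\bH^{n-1}$. By Lemma~\ref{lem:pencil}, the image of $\bE$ is the local system $\bH_{\van}$ with fibre $H_{\van}$. Let $\bK$ be the kernel of $\bE\to\bH_{\van}$. The cokernel of $H^1_c(B,\bE)\to H^1_c(B,\bH_{\van})$ embeds in $H^2_c(B,\bK)$, which is small by~\eqref{eq:small}. Next, by the Lefschetz hyperplane theorem $\bH^{n-1}/\bH_{\van}$ is the constant motive $C=H^{n+1}(X)(1)$, of weight $n-1$. The cokernel of $H^1_c(B,\bH_{\van})\to H^1_c(B,\bH^{n-1})$ embeds in $H^1_c(B,\Q)\otimes C$. As $B$ is a rational curve, this motive is pure of weight $n-1$, and so is small. Therefore~\eqref{eq:goal} has small cokernel.

\smallskip
Finally, Theorem~\ref{thm:motives}(2) gives $M^\perp\cong(H^n(X)/M)^\vee(-n)\cong H^n(X)/M$. This motive is negligible by Step 3, so $M^\perp\subset N(X)$. Step 2 completes the proof.
\end{proof}

\begin{example}\label{ex:surface}
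Let $X$ be a surface. A negligible motive of weight two is a sum of copies of $\Q(-1)$, so by the Lefschetz $(1,1)$ theorem $N(X)$ is spanned by divisor classes. Together with Lemma~\ref{lem:divisor}, this shows that $f_v$ is a diagonal \emph{if and only if} $v$ is a $\Qb$-linear combination of divisor classes.
\end{example}

\subsection{Classes Whose Series Is Integral}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For almost all $\fp$ the chart, the class $v$, the form $\Omega$ and the equality $v|_U=[\Omega]$ extend over $\mO_\fp$. Let $\widehat U$ be the $p$-adic completion of the model of $U$. Since $z$ is \'etale, there is a unique $\sigma$-linear Frobenius lift $\Phi$ on $\widehat U$ with $\Phi^*z_i=z_i^p$. On expansions at $P$ it acts by $h(z)\mapsto h^\sigma(z^p)$. Thus, for any $n$-form $\Xi$ on $\widehat U$,
\begin{equation}\label{eq:frob}
a_{pm}\big(p^{1-n}\Phi^*\Xi\big)=p\,\sigma\big(a_m(\Xi)\big).
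\end{equation}

Put $v_j=p^{-j}\psi^jv\in H_\fp$, and let $\Omega_j$ be a form on $\widehat U$ representing $v_j$, with $\Omega_0=\Omega$. We have $\phi v_{j+1}=p^{n-1}v_j$. By Proposition~\ref{prop:mazur}(3), $v_{j+1}=\iota y$ for some $y\in H^n(\mN)$. As $H_\fp$ is torsion-free, $\phi'y=v_j$. On $\widehat U$ the complex $\mN$ agrees with the de Rham complex in degrees $n-1$ and $n$, so the restriction of $y$ is represented by $\Omega_{j+1}$. Hence $\Omega_j-p^{1-n}\Phi^*\Omega_{j+1}$ is exact on $\widehat U$. Equations~\eqref{eq:exact} and~\eqref{eq:frob} now give
\[ a_{pm}(\Omega_j)\equiv p\,\sigma\big(a_m(\Omega_{j+1})\big)\pmod{pm\,\mO_\fp}. \]
When $p\nmid m$ we trivially have $a_m(\Omega_j)\in m\,\mO_\fp$ for all $j$. By induction on the $p$-adic valuation of $m$, the congruence extends this to every $m$. The case $j=0$ is the claim.
\end{proof}

Applying both parts of Theorem~\ref{thm:main} to each connected component, we obtain the statement used in the rest of the paper.

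\begin{corollary}\label{cor:key}
Assume \textup{(I)}. Let $X$ be smooth and projective of pure dimension $n\geq2$, and let $v\in H^n_{\dR}(X)$. If for almost all $\fp$ we have $\psi^jv\in p^jH_\fp$ for all $j\geq0$, then $v\in N(X)_{\dR}$.
\end{corollary}

%-------------------------------------------------
\section{Consequences of Christol's Conjecture}
\label{sec:consequences}
%-------------------------------------------------

We take the rows of Table~\ref{tab:main} in order. In the first two cases we prove more than the table states.

\subsection{Effectivity}

\begin{theorem}\label{thm:effective}
Assume \textup{(I)}. If all Hodge types $(a,b)$ of a pure motive $M$ over $\Qb$ satisfy $a,b\geq0$, then $M$ is effective.
\end{theorem}

\begin{proof}
We may assume that $M\neq0$, so that its weight $w$ is non-negative. By Theorem~\ref{thm:motives}(2) there is a least $c\geq0$ for which $M'=M(-c)$ is effective. Suppose that $c\geq1$. Then $M'$ is a summand of $H^n(Y)$, where $Y$ has pure dimension $n=w+2c\geq2$, and $\Fil^nM'_{\dR}=0$. Applying the projector onto $M'$ to Proposition~\ref{prop:mazur}(2) gives $\psi M'_\fp\subset pM'_\fp$ for almost all $\fp$. Every class in $M'_{\dR}$ therefore satisfies the hypothesis of Corollary~\ref{cor:key}, and $M'\subset N(Y)$. But then $M'(1)$ is effective, contrary to the choice of $c$.
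\end{proof}

Row 1 is the case $M=H^k(X)(c)$, and the embedding in $H^{k-2c}(Y)$ that we obtain is motivated. The standard conjecture of Lefschetz type makes motivated correspondences algebraic~\cite{And96}. Together with (I), it therefore implies that $H^k(X)$ is supported in codimension $c$, as the generalized Hodge conjecture predicts.

\subsection{Frobenius-Invariant Classes}

\begin{theorem}\label{thm:ogus}
Assume \textup{(I)}. Let $X$ be smooth and projective over a number field $K$. If $v\in H^{2c}_{\dR}(X/K)$ satisfies $\phi_\fp v=p^cv$ for almost all $\fp$, then $v$ is a motivated class, and hence an absolute Hodge class. If $c=1$, it is a $\Q$-linear combination of divisor classes.
\end{theorem}

\begin{proof}
We first show, by induction on $c$, that $v$ is a $\Qb$-linear combination of motivated classes. This is clear for $c=0$. For $c\geq1$ we may embed $H^{2c}(X)$ as a summand in the cohomology of a variety of pure dimension $2c$, and so assume that $\dim X=2c$. Then $\psi v=p^cv$, and Corollary~\ref{cor:key} gives $v\in N(X)_{\dR}$. Embed $N(X)(1)$ as a summand of some $H^{2c-2}(Y)$. The image $v'$ of $v$ satisfies $\phi_\fp v'=p^{c-1}v'$ for almost all $\fp$. By induction $v'$ is a combination of motivated classes, and projecting back shows the same for $v$.

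Write $v=\sum\lambda_i\xi_i$, where the $\xi_i$ are linearly independent motivated classes. Enlarge $K$ to a Galois extension of $\Q$ over which the $\lambda_i$ and $\xi_i$ are defined. For almost all $\fp$ we have $\phi_\fp\xi_i=p^c\xi_i$, so each $\lambda_i$ is fixed by almost all Frobenius elements. By Chebotarev's theorem $\lambda_i\in\Q$. The last assertion follows from the Lefschetz $(1,1)$ theorem.
\end{proof}

\subsection{Ordinary Primes}
Call $\fp$ \emph{ordinary} for $X$ if the Newton and Hodge polygons agree in every degree. Failure of ordinarity gives only half of the divisibility required by Theorem~\ref{thm:main}(b). We recover the other half by squaring.

\begin{lemma}\label{lem:square}
Let $Y$ be smooth and projective of pure dimension $n\geq1$. Let $M$ be a summand of $H^n(Y)$ for which $\Fil^nM_{\dR}$ is a line, spanned by $\Theta$, and put $v=\Theta\otimes\Theta\in H^{2n}_{\dR}(Y\times Y)$. Then $v\notin N(Y\times Y)_{\dR}$. For almost all $\fp$, if every slope of $\phi_\fp$ on $M$ is less than $n$, then $\psi^jv$ is divisible by $p^j$ for all $j\geq0$.
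\end{lemma}

\begin{proof}
The first claim holds because $v$ is a non-zero element of $\Fil^{2n}$. For the second, Proposition~\ref{prop:mazur}(2) gives $\psi M_\fp\subset\mO_\fp\Theta+pM_\fp$. All slopes of $\psi$ on $M$ are positive, so $\psi$ is nilpotent on $M_\fp/pM_\fp$. It preserves the line spanned by $\Theta$ in this quotient, and must therefore kill it. Hence $\psi\Theta\in pM_\fp$ and $\psi^2M_\fp\subset pM_\fp$, which gives
\[ \psi^j\Theta\in p^{\lceil j/2\rceil}M_\fp. \]
It remains to note that $\psi^jv=\psi^j\Theta\otimes\psi^j\Theta$.
\end{proof}

\begin{example}
Let $A$ be an abelian variety of dimension $n\geq1$ over a number field, and take $M=H^n(A)$. The slope $n$ occurs in $M$ exactly at the ordinary primes. By Lemma~\ref{lem:square} and Theorem~\ref{thm:main}, the series $f_{\Theta\otimes\Theta}$ is D-finite, is not a diagonal, and is integral at all but finitely many non-ordinary primes. No conjecture is used here. If $A$ had only finitely many ordinary primes, one of the coordinates of this series over $\Q$ would be a counterexample to Christol's conjecture.
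\end{example}

\begin{theorem}\label{thm:ordinary}
Assume \textup{(I)}. Every smooth projective variety $X$ over a number field has infinitely many ordinary primes.
\end{theorem}

\begin{proof}
Suppose that almost all primes are non-ordinary. This remains true over any finite extension of the base field. For each degree $k$ and each $0\leq l\leq k$, put
\[ r=\dim\Fil^lH^k_{\dR}(X),\qquad \mu=\sum_{i\geq l}i\,h^{i,k-i}(X),\qquad
M_{k,l}=\Big(\textstyle\bigwedge^rH^k(X)\Big)(rk-\mu). \]
The motive $M_{k,l}$ is pure of weight $w_{k,l}=2\mu-rk$. Its Hodge types are non-negative, and the type $(w_{k,l},0)$ occurs exactly once.

By Proposition~\ref{prop:mazur}(1), the $r$ largest slopes of $H^k(X)$ have sum at most $\mu$. The slopes of $M_{k,l}$ are therefore at most $w_{k,l}$. This value is attained exactly when the Newton polygon of $H^k(X)$ meets the Hodge polygon at abscissa $\dim H^k(X)-r$. As $l$ varies, these abscissas run through all vertices of the Hodge polygon. If the Newton polygon passes through all of them, then by convexity the two polygons agree.

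Let $M=\bigotimes_{k,l}M_{k,l}$, of weight $n=\sum w_{k,l}$. Its Hodge types are non-negative and $\Fil^nM_{\dR}$ is a line. At a non-ordinary prime all of its slopes are less than $n$. Their mean is $n/2$, so $n\geq1$. By Theorem~\ref{thm:effective}, $M$ is a summand of $H^n(Y)$ for some $Y$ of pure dimension $n$. The class $v$ of Lemma~\ref{lem:square} now contradicts Corollary~\ref{cor:key}.
\end{proof}

\begin{example}
Let $G\in\Z[x_0,\dots,x_d]$, with $d\geq2$, be a form of degree $d+1$ defining a smooth hypersurface $X$. The Laurent polynomial $S=G/(x_0\cdots x_d)$ describes a weighted step set in a lattice of rank $d$. The constant term $e_m$ of $S^m$ counts its closed walks of length $m$. The residue of $e_{p-1}$ modulo $p$ is the Hasse invariant of $X$, which is non-zero at ordinary primes. So Christol's conjecture implies that $p\nmid e_{p-1}$ for infinitely many primes $p$, for every such step set.
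\end{example}

\begin{example}
By Scholl~\cite{Scholl}, the cusp form $\sum\tau(m)q^m$ has a motive which is a summand of $H^{11}$ of a smooth projective variety. Its Hodge types are $(11,0)$ and $(0,11)$, and its Frobenius polynomial at $p$ is $x^2-\tau(p)x+p^{11}$. At an ordinary prime of that variety the two polygons agree on each summand, so $p\nmid\tau(p)$. Christol's conjecture thus implies that this happens for infinitely many $p$.
\end{example}

%-------------------------------------------------
\section{Conclusion}
\label{sec:conclusion}
%-------------------------------------------------

For the transcendental D-finite quadrant models, a diagonal representation comes from the symmetries of the step set. Christol's conjecture asks for one from a differential equation and integrality alone. We have shown that such a representation carries geometric information: it realizes a prescribed cohomology class in lower degree on a new variety. A general construction would therefore settle every problem in Table~\ref{tab:main}.

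Two questions remain. The first is whether the converse of Theorem~\ref{thm:main}(a) holds in all dimensions. It holds for surfaces by Example~\ref{ex:surface}, and in general it follows from Lemma~\ref{lem:divisor} and the standard conjecture of Lefschetz type. The second is whether (I) can be proved for diagonals in three variables, the class which contains the generating functions of the 19 quadrant models.

\end{document}
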